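# Duality for the failure of the telescope conjecture at height two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burklund, Hahn, Levy and Schlank proved that the fiber $F$ of $L_2^f\mathbb S\to L_2\mathbb S$ is nonzero. For $p\ge5$ we prove that the Brown–Comenetz dual of $F$ is the double suspension of the $F$-local sphere, and we identify this sphere with a twisted form of $\mathrm{TR}$ of the Adams summand. One cohomology theory therefore computes the failure of the height two telescope conjecture for every spectrum. We express all integral homotopy groups of $F$ through unlocalized trace invariants, and evaluate $\pi_mF$ for $2-2p\le m\le 4p-8$.

## 1. Introduction

Stable homotopy theory has two notions of height at most $n$. The localization $L_n^f$ kills the finite complexes of type greater than $n$ and records periodic homotopy groups. The localization $L_n$ is defined by Morava $E$-theory and is governed by formal groups. Ravenel's telescope conjecture [Rav] asserted that the two agree. Mahowald and Miller proved this for $n=1$. Burklund, Hahn, Levy and Schlank [BHLS] disproved it for all $n\ge2$, by finding algebraic $K$-theory spectra on which the localizations differ.

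At height two the discrepancy is measured by
$$F:=\operatorname{fib}(L_2^f\mathbb S\to L_2\mathbb S).$$
Both localizations are smashing, so the fiber of $L_2^fX\to L_2X$ is $F\otimes X$. The main theorem of [BHLS] exhibits spectra $X$ with $F\otimes X\neq0$. We give a formula for $\pi_*(F\otimes X)$ valid for every $X$.

Let $\ell$ be the $p$-complete connective Adams summand, with the Adams operation $\psi=\psi^{1+p}$. Write $\mathrm{TR}(\ell;\psi)$ for $\mathrm{TR}$ of $\ell$ with coefficients in the bimodule obtained by twisting one action by $\psi$.

**Theorem A.** *Let $p\ge5$. The Brown–Comenetz dual of $F$ is*
$$IF\simeq\Sigma^2L_F\mathbb S\simeq\Sigma^2L_{T(2)}\mathrm{TR}(\ell;\psi).$$
*Consequently, for every spectrum $X$ there is a natural isomorphism*
$$\operatorname{Hom}\big(\pi_m\operatorname{fib}(L_2^fX\to L_2X),\ \mathbb Q_p/\mathbb Z_p\big)\cong\big[\Sigma^{-m-2}X,\ L_{T(2)}\mathrm{TR}(\ell;\psi)\big].$$

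### 1.1. Integral homotopy groups

The duality comes with a gap in the homotopy of $F$, and on each side of the gap the telescopic localization can be removed. Let $\mathcal J$ be the fiber of $\mathrm{THH}(\ell;\psi)\to\mathrm{THH}(\mathbb Z_p)$. Let $\mathrm{TR}_c$ be the colimit-preserving variant of $\mathrm{TR}$ in Definition 2.2.

**Theorem B.** *Let $p\ge5$. There is a map $i_*\colon\mathrm{TR}(\mathbb Z_p)\to\mathrm{TR}(\ell;\psi)$ such that*
$$\tau_{\ge0}F\simeq\Sigma^{-1}\mathrm{TR}_c(\mathcal J)/p^\infty,\qquad I(\tau_{<0}F)\simeq\Sigma^2\operatorname{cof}(i_*).$$
*For $2-2p\le m\le4p-8$,*
$$\pi_mF\cong\begin{cases}\bigoplus_{j\ge1}\mathbb Z/p^j& m\le-3,\\ \mathbb Q_p/\mathbb Z_p\oplus\bigoplus_{j\ge1}\mathbb Z/p^j& m=-2,\\ \bigoplus_{j\ge0}\mathbb Z/p& m=2p-2,\\ 0&\text{otherwise.}\end{cases}$$
*Moreover $\pi_0L_F\mathbb S\cong W(\mathbb Z_p)/([1+p]-1)$ as a ring, where $W$ denotes the $p$-typical Witt vectors.*

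In particular, $L_2^f\mathbb S\to L_2\mathbb S$ is an isomorphism on $\pi_m$ for $0\le m\le2p-3$. The first non-negative degree in which $F$ has homotopy is exactly $2p-2$.

### 1.2. The proof

We first show that $F$ is the monochromatic layer of $\mathrm{TR}_c(\ell;\psi)$. The starting point is that the equivariant diagonal of a highly suspended type 2 complex is $T(2)$-locally null. This lets us compare the sphere with rings of height one, where cyclotomic redshift applies.

We then prove a local duality between $\mathrm{TR}_c$ and $\mathrm{TR}$. The Segal conjecture makes the dual of $\mathrm{TR}_c$ a module whose geometric fixed points are free of rank one. A single class in the Tate spectral sequence forces this module to be free.

Finally, $\mathrm{TR}_c(\mathcal J)$ is $T(1)$-acyclic. So $F$ is an extension of a connective spectrum by the dual of one, and both theorems follow.

### 1.3. Earlier work

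For $p\ge7$ and $k\gg0$, [BHLS, §7] computes the mod $(p,v_1)$ homotopy of $F\otimes K(\ell^{hp^k\mathbb Z})$. Devalapurkar, Hahn, Lee and Yuan [DHLY] prove that $\mathbb S_{T(2)}\to L_{T(2)}K(L_{K(1)}\mathbb S)$ is descendable, and we use their theorem. Conjectural descriptions of height two telescopes appear in [MRS, BBBCX].

Theorem A is a counterpart for $F$ of Gross–Hopkins duality [GH]. Arithmetic duality for the trace invariants of ring spectra was proposed by Rognes [Rog] and observed in the computations of [HRW, AKHW]; see also [MR].

Several ideas are borrowed. The removal of the twist in Lemma 4.2 is from [BHLS, §4.2]. Lemma 4.2 and Corollary 4.4 are versions of results of Lee–Levy [LL] and [BHLS, §7.4]. Proposition 2.8(1) is modelled on Mathew's theorem that $K(1)$-local $\mathrm{TR}$ is truncating on connective $\mathbb Z$-algebras [Mat]. The word "almost" refers to Faltings' almost mathematics.

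### 1.4. What remains open

Our results concern height two and $p\ge5$ only. Outside the stated range, we reduce $\pi_mF$ to connective spectra but do not evaluate it.

One would most like to know that no smashing localization lies strictly between $L_2$ and $L_2^f$. We have not proved this. Theorem B gives only that $F$ is indecomposable, since $[F,F]=\pi_0L_F\mathbb S$ is a local ring.

### 1.5. Contents

Section 2 introduces $\mathrm{TR}_c$. Section 3 relates it to the $T(2)$-local sphere. Section 4 proves local duality, and Section 5 proves Theorems A and B.

### Notations and conventions

1. We fix $p\ge5$ and put $q=2p-2$ and $a=(1+p)^{p-1}$, so that $\psi v_1=av_1$.
2. We put $\Gamma_nX=\operatorname{fib}(X\to L_n^fX)$ and $M_n^fX=\operatorname{cof}(\Gamma_nX\to\Gamma_{n-1}X)$. Thus $\Gamma_0X=\Sigma^{-1}X/p^\infty$, and $M_n^fX$ depends only on $L_{T(n)}X$.
3. Ring spectra, trace invariants, and equivariant and polygonic spectra are $p$-completed. Spectra of the form $\Gamma_nX$ are not.
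4. We put $G=\mathbb Z_p$ and $G_k=G/p^kG$. Connectivity bounds on polygonic spectra and $G$-spectra are uniform in the subgroup.
5. We write $V(n)$ for the Smith–Toda complexes, $n\le2$. Recall that $V(1)$ is a homotopy commutative and associative ring spectrum, and that it acts on $V(2)$.

## 2. TR with compact support

In this section we construct $\mathrm{TR}_c$ and find maps which become equivalences on it after telescopic localization.

### 2.1. Polygonic spectra

**Recollection 2.1** ([KMN]). A $p$-typical polygonic spectrum $Y$ consists of spectra $Y_j$ with $G_j$-action, for $j\ge0$, and equivariant maps $\varphi\colon Y_j\to Y_{j+1}^{tC_p}$. We call the $Y_j$ its *sectors*. Colimits and tensor products are formed sectorwise. A cyclotomic spectrum gives a polygonic spectrum with equal sectors. For $Y$ bounded below,
$$\mathrm{TR}(Y)=\operatorname{map}(\mathbb S,Y)=\operatorname{fib}\Big(\varphi-\mathrm{can}\colon\prod_{j\ge0}Y_j^{hG_j}\to\prod_{j\ge1}Y_j^{tG_j}\Big).\tag{2.1}$$
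This is the limit of spectra $\mathrm{TR}^J(Y)$ built from the $(Y_j)_{hG_j}$ with $j<J$. In particular, $\mathrm{TR}$ preserves connectivity.

For a genuine $G$-spectrum $X$, let $X(k)$ be its $p^kG$-fixed points, and put
$$\Phi^kX=\operatorname{cof}\big(X(k+1)_{hC_p}\to X(k)\big),\qquad\Omega^kX=\operatorname{fib}\big(X(k)\to X(k+1)^{hC_p}\big).$$
The geometric fixed points $\Phi^k$ define a symmetric monoidal functor $\Phi$ to polygonic spectra. Its right adjoint $\rho$ satisfies
$$\rho Y(k)=\mathrm{TR}(Y\otimes\Phi\mathbb S^{G_k})=\mathrm{TR}\big((Y_{j+k})_j\big).$$
If $Y$ is bounded below, then $\Phi\rho Y\simeq Y$. If $X$ is bounded below, the Tate orbit lemma [NS] gives
$$\Omega^kX\simeq\operatorname{fib}\big(\varphi\colon\Phi^kX\to(\Phi^{k+1}X)^{tC_p}\big).\tag{2.2}$$

**Definition 2.2.** Let $\chi_k$ be the standard character $G\to G_k\subset\mathbb C^\times$. The $p$-th power maps $S^{\chi_{k+1}}\to S^{\chi_k}$ define a $G$-spectrum $\mathfrak m=\operatorname{colim}_kS^{-\chi_k}$. The Euler classes give a map $\mathfrak m\to\mathbb S$, which is an equivalence after applying $\Phi$. We put
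$$\mathrm{TR}_c(Y)=(\mathfrak m\otimes\rho Y)(0).$$

The unit circle of $\chi_k$ is $\mathbb R/p^k\mathbb Z$. Hence
$$(\mathfrak m\otimes X)(i)\simeq\operatorname{fib}\big(X(i)\to(\operatorname{colim}_kX(k))^{hp^i\mathbb Z}\big).\tag{2.3}$$

**Lemma 2.3.** *Let $X$ be a bounded below $G$-spectrum.*

1. *If $\Phi X=0$, then $\mathfrak m\otimes X=0$. In particular, $\mathfrak m\otimes\mathfrak m\simeq\mathfrak m$.*
2. *If $X\to\underline{\operatorname{Hom}}(\mathfrak m,X)$ is an equivalence, then so is $X\to\rho\Phi X$.*
3. *The functor $Y\mapsto\mathfrak m\otimes\rho Y$ preserves colimits of connective polygonic spectra.*

*Proof.* (1) Since we may replace $G$ by $p^iG$, it suffices to treat $(\mathfrak m\otimes X)(0)$. As $\Phi X=0$, transfers identify the $k$-th transition map in this colimit with
$$(S^{-\chi_k}\otimes X(k+1))_{hG_{k+1}}\to(S^{-\chi_{k+1}}\otimes X(k+1))_{hG_{k+1}}.$$
The Borel equivariant map $\mathbb F_p\otimes S^{-\chi_k}\to\mathbb F_p\otimes S^{-\chi_{k+1}}$ has degree $p$, so it is null. The colimit is thus $\mathbb F_p$-acyclic, bounded below and $p$-complete. Hence it vanishes.

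(2) Since $\Phi\mathfrak m\simeq\mathbb S$, the spectrum $\rho\Phi X$ also satisfies the hypothesis. So does the cofiber $X'$ of the unit. By (1),
$$\operatorname{map}(X',X')=\operatorname{map}(\mathfrak m\otimes X',X')=0.$$

(3) Apply (1) to the cofiber of $\operatorname{colim}\rho Y_\alpha\to\rho\operatorname{colim}Y_\alpha$. ∎

**Lemma 2.4.** *For a bounded below cyclotomic spectrum $Y$ and any $i$, the spectrum $\Sigma(\mathfrak m\otimes\rho Y)(i)$ is a retract of $\mathrm{TC}(Y\otimes\mathrm{THH}(\mathbb S[x]))$.*

*Proof.* Shifting sectors does not change $Y$, so assume $i=0$. For a bounded below polygonic spectrum $Z$, let $\Pi Z$ and $SZ$ be the product and the sum of the spectra $\operatorname{Coind}_{G_j}^{\mathbb T}Z_j$. Both are cyclotomic spectra, and $\mathrm{TC}(\Pi Z)=\mathrm{TR}(Z)$ [KMN, Theorem A]. Put $Y^k=\Phi S^{-\chi_k}\otimes Y$ and consider
$$\operatorname{colim}_k\Pi Y^k\longleftarrow\operatorname{colim}_kSY^k\longrightarrow SY.$$

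The right map is an equivalence, because $Y^k\to Y$ is an equivalence on the sectors $j<k$. The cofiber of the left map depends only on the sectors $j\gg k$. There $Y^k\to Y^{k+1}$ is null after tensoring with $\mathbb F_p$, which commutes with uniformly bounded below products. So the left map is an equivalence too.

The functor $\mathrm{TC}$ preserves colimits of connective cyclotomic spectra [CMM, Theorem 2.7]. Therefore $\mathrm{TR}_c(Y)\simeq\mathrm{TC}(SY)$. Finally,
$$\Sigma SY\simeq Y\otimes\bigoplus_j\mathbb S[\mathbb T/G_j]$$
by the recognition lemma of [BHLS, §2.1]. The last factor is the summand of $\mathrm{THH}(\mathbb S[x])$ in weights $p^j$. ∎

### 2.2. Almost equivalences

Fix $h\in\{1,2\}$ and write $L=L_{T(h)}$. We use Kuhn's theorem that Tate constructions for finite groups vanish in $\mathrm{Sp}_{T(h)}$ [Kuh]. In particular, homotopy fixed points for finite groups preserve $T(h)$-local colimits.

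**Definition 2.5.** A *tower* $\mathcal F$ is a presheaf of $T(h)$-local spectra on the finite orbits of $G$. Write $\mathcal F(k)$ for its value on $G_k$, and put
$$\delta_i\mathcal F=\operatorname*{colim}_{k\ge i}\ \operatorname{fib}\big(\mathcal F(k)^{hp^iG_k}\to\mathcal F(k)^{hp^i\mathbb Z}\big).$$
A map of towers is an *almost equivalence* if it is an equivalence on every $\delta_i$. A map of bounded below polygonic spectra is an *$h$-almost equivalence* if $L\rho$ of it is an almost equivalence.

The functors $\delta_i$ preserve colimits, and $\delta_i\simeq\delta_{i+1}^{hC_p}$. It is therefore enough to test $i\gg0$.

**Lemma 2.6.**

1. *If every $\Phi^kX$ is $T(h)$-acyclic, then $LX(k)\simeq(LX(k+1))^{hC_p}$ and $\delta_iLX\simeq L(\mathfrak m\otimes X)(i)$.*
2. *The functors $\delta_iL\rho$ preserve colimits of connective polygonic spectra.*
3. *Let $Z$ be a pointed $G$-space with open stabilizers. Then $L\Sigma^\infty Z^{p^\bullet G}\to L\rho\Phi\Sigma^\infty Z$ is an almost equivalence.*

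*Proof.* In (1), the transfer $L(X(k+1)_{hC_p})\to LX(k)$ is an equivalence. Its composite with restriction is the norm, which is also an equivalence. The formula for $\delta_i$ follows from (2.3).

By (1) and Lemma 2.3(1), a $\Phi$-equivalence between bounded below $G$-spectra induces an almost equivalence. This proves (2). It also allows us to replace $\rho\Phi\Sigma^\infty Z$ by $\Sigma^\infty Z$ in (3). Now
$$(\Sigma^\infty Z)(k)=\operatorname*{colim}_{m\ge k}\big(\Sigma^\infty_{G_m}Z^{p^mG}\big)^{p^kG_m}.$$
So $\delta_iL\Sigma^\infty Z$ is a colimit over pairs $k\le m$. The pairs with $k=m$ are cofinal, and they compute $\delta_i$ of the source. ∎

### 2.3. Twisted THH

**Recollection 2.7** ([KMN, Theorem D]; [BHLS, §2.1]). For a ring $A$ and a bimodule $B$, the spectra $\mathrm{THH}(A;B^{\otimes_Ap^j})$ form a polygonic spectrum $\mathrm{THH}(A;B)$. This construction is symmetric monoidal and preserves sifted colimits.

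Put $N(X)=\mathrm{THH}(\mathbb S;X)$. Its sectors are $X^{\otimes G_j}$. For a pointed space $Z$ we have $N(\Sigma^\infty Z)=\Phi\Sigma^\infty\operatorname{colim}_kZ^{\wedge G_k}$, the colimit being taken along diagonals. The bar resolution of $B$ gives
$$\mathrm{THH}(A;B)\simeq|N(B\otimes A^{\otimes\bullet})|.\tag{2.4}$$

Suppose that $A$ is a commutative ring with a $\mathbb Z$-action generated by $\psi$. Taking $B=A_\psi$ gives a commutative algebra $\mathrm{THH}(A;\psi)$. Its $j$-th sector is the orbit object $A_{hp^j\mathbb Z}$, formed in commutative rings, with the residual $G_j$-action.

**Proposition 2.8.**

1. *For $A=\ell$ or $A=\mathbb Z_p$, the unit $\mathbb S\to\mathrm{THH}(A;\psi)$ is a $1$-almost equivalence.*
2. *There is a connective $T(2)$-acyclic $\mathbb E_1$-ring $Q$ such that $\mathbb S\to Q$ is a $T(1)$-equivalence and $\mathbb S\to\mathrm{THH}(Q)$ is a $2$-almost equivalence.*

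*Proof.* Let $Z$ be a pointed space. By Lemma 2.6(3), the map $\mathbb S\to N(\mathbb S\oplus\Sigma^\infty Z)$ is an $h$-almost equivalence whenever all $\delta_i$ vanish on the tower
$$\mathcal F_Z(k)=L\Sigma^\infty\big((S^0\vee Z)^{\wedge G_k}/S^0\big).$$

(1) Each $A^{\otimes r}$ is the cofiber of a map $X\to\mathbb S$ with $X$ $2$-connective. It is therefore the realization of $\mathbb S\oplus X^{\oplus\bullet}$. Moreover, $X$ is a sifted colimit of finite wedges of $2$-spheres. By (2.4) and Lemma 2.6(2), it suffices to treat $\mathcal F_Z$ for such a wedge $Z$.

Then $\mathcal F_Z(k)$ is a sum of spectra induced from spheres $S^U$, where $U$ is a nonzero free complex permutation representation of a subgroup $H\subseteq G_k$. Let $H'\subseteq G_{k+2}$ be the preimage of $H$. The map to level $k+2$ is induced from an inclusion $U\subset U'$, and $U'/U$ contains every character of $H'$ of order $|H'|$ or $|H'|/p$.

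In $KU^0(BH')/p=\mathbb F_p[x]/x^{|H'|}$, the Euler class of $U'/U$ is thus divisible by $x^{2(1-1/p)|H'|}=0$. So the two-step transition maps of $KU/p\otimes\mathcal F_Z$ are equivariantly null. Since $KU/p$ and $T(1)$ are Bousfield equivalent, $\delta_i\mathcal F_Z=0$.

(2) Call $Z$ *thin* if the diagonal $L\Sigma^\infty Z\to L\Sigma^\infty Z^{\wedge p}$ is null in $\mathrm{Sp}_{T(2)}^{BC_p}$. Thin spaces are closed under wedges, and under smash products with any pointed space.

Suppose $Z$ is thin. Then the $C_p$-equivariant diagonal of $L\Sigma^\infty(S^0\vee Z)$ factors through the unit summand. The diagonal from level $k$ to level $k+1$ is obtained from this one by tensor induction from $C_p$ to $G_{k+1}$. So it also factors through the unit, and $\mathcal F_Z$ has null transition maps.

Next let $Z_0$ be a finite space of type $2$. The spectrum $(L\Sigma^\infty Z_0^{\wedge p})^{tC_p}$ is $L_2^f$-local and $T(2)$-acyclic. Hence $DZ_0\otimes L\Sigma^\infty Z_0^{\wedge p}$ has zero Tate construction. It follows that the diagonal of $Z_0$ is killed by the $e$-th power of the Euler class of the reduced complex regular representation, for some $e$. This says that $\Sigma^{2e}Z_0$ is thin.

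Choose a $v_2$-self map $v\colon\Sigma^dV(1)\to V(1)$ with $d$ so large that $X=\Sigma^dV(1)\otimes DV(1)$ is the suspension spectrum of a thin space. Let $f\colon X\to\mathbb S$ be adjoint to $v$. Let $Q$ be the $\mathbb E_1$-pushout of the two maps from the free algebra $\mathbb S\{X\}$ to $\mathbb S$ given by $f$ and $0$.

The map $v\otimes Q$ is null, so $Q$ is $T(2)$-acyclic. We also have $Q=|\mathbb S\{X^{\oplus\bullet}\}|$. Every tensor power of $\mathbb S\{X^{\oplus m}\}$ has the form $\mathbb S\oplus\Sigma^\infty Z$ with $Z$ thin and $T(1)$-acyclic. The remaining claims follow from (2.4) and Lemma 2.6(2). ∎

## 3. The sphere and twisted TR

In this section we relate $F$ to the polygonic ring $\mathcal T:=\mathrm{THH}(\ell;\psi)$. We write $L=L_{T(2)}$.

**Recollection 3.1.** Let $\mathbb S(k)=\mathbb S_{T(2)}[\omega_{p^{k+1}}]^{h\mathbb F_p^\times}$ be the tower of cyclotomic $G_k$-Galois extensions, with colimit $\mathbb S(\infty)$; see [BHLS, §6.3]. Put $R(k)=\tau_{\ge0}(L_{K(1)}\ell)^{hp^k\mathbb Z}$. The $K(1)$-localizations of the $R(k)$ form the corresponding tower at height one. Their $p$-completed colimit is $\ell$, as one sees on homotopy groups. We use three results.

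**(a) Purity** ([LMMT, CMNN]; [BHLS, Theorem 6.1]). If $A$ is a connective $T(2)$-acyclic $\mathbb E_1$-ring, then
$$LK(L_{T(1)}A)\simeq LK(A)\simeq L\mathrm{TC}(A).$$

**(b) Cyclotomic redshift** [BCSY, Theorem B]. For a $T(1)$-local ring $A$ there is a natural equivariant equivalence $LK(A)[\omega_{p^k}]\simeq LK(A[\omega_{p^k}])$.

Take $\mathbb F_p^\times$-fixed points and use (a). This gives a map of towers of commutative rings $\mathbb S(\bullet)\to LK(R(\bullet))$. It induces equivalences
$$\mathbb S(k)\otimes LK(R(0))\simeq LK(R(k)),\qquad \mathbb S(k)\otimes LK(R(0)[x])\simeq LK(R(k)[x]).$$

**(c) Cyclotomic completion.** We have $\mathbb S(\infty)^{h\mathbb Z}\simeq\mathbb S_{K(2)}$.

Indeed, both rings define smashing localizations of $\mathrm{Sp}_{T(2)}$. They agree on $LK(L_{K(1)}\mathbb S)$ by [BHLS, §7.3]. This algebra is descendable by [DHLY], so tensoring with it is conservative.

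**Lemma 3.2.** *For each $i$, the composite $\mathbb S(i)\to LK(R(i))\to L\rho\mathrm{THH}(R(i))$ is an almost equivalence. Here the source is the constant tower.*

*Proof.* Let $Q$ be as in Proposition 2.8. The maps $Q\to Q\otimes R(0)\leftarrow R(0)$ are $T(1)$-equivalences of connective $T(2)$-acyclic rings, and remain so after adjoining $x$. By (a) and Lemmas 2.4 and 2.6(1), they induce $2$-almost equivalences on $\mathrm{THH}$. Hence $\mathbb S\to\mathrm{THH}(R(0))$ is a $2$-almost equivalence. Lemma 2.6(3), with $Z=S^0$, now gives the case $i=0$.

For general $i$, let $Y$ be the cofiber of the map of connective cyclotomic spectra
$$K(R(i))\otimes_{K(R(0))}\mathrm{THH}(R(0))\to\mathrm{THH}(R(i)).$$
By (a) and (b), $\mathrm{TC}(Y\otimes\mathrm{THH}(\mathbb S[x]))$ is $T(2)$-acyclic. So is $Y$. The displayed map is therefore a $2$-almost equivalence, by Lemmas 2.4 and 2.6(1). By Lemma 2.6(2) and (b), its source has the same $\delta$'s as $\mathbb S(i)\otimes L\rho\mathrm{THH}(R(0))$. We conclude by the case $i=0$. ∎

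**Construction 3.3.** For a finite $G$-set $S$ there is a natural equivalence $\mathrm{THH}(\mathbb S^S;\psi)\simeq\Phi\mathbb S^S$ of commutative algebras. To see this, note that both sides have sectors $\mathbb S^{S^{p^jG}}$. By the Segal conjecture, their Frobenius maps are given by natural endomorphisms of the functors $S\mapsto S^{p^jG}$. These are elements of $G_j$, and can be absorbed into the identification inductively.

Let $A(\bullet)$ be a presheaf of connective commutative rings on the finite orbits of $G$, with colimit $A(\infty)$. The maps $A(k)\to A(\infty)\otimes\mathbb S^{G_k}$ are equivariant from the trivial $\mathbb Z$-action to the diagonal one. The trace therefore gives maps
$$\theta_A\colon K(A(k))\to\mathrm{TR}(A(k))\to\mathrm{TR}\big(\mathrm{THH}(A(\infty);\psi)\otimes\Phi\mathbb S^{G_k}\big)=\rho\mathrm{THH}(A(\infty);\psi)(k).$$
They are natural in the orbit and in $A$.

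**Proposition 3.4.** *There is an equivalence $F\simeq M_2^f\mathrm{TR}_c(\mathcal T)$. The unit $\mathbb S\to L\mathrm{TR}(\mathcal T)$ is an $F$-equivalence.*

*Proof.* We show that $\mathbb S(\bullet)\to LK(R(\bullet))\to L\rho\mathcal T$ is an almost equivalence. Apply Construction 3.3 to $k\mapsto R(\min(i,k))$. This gives maps
$$\mathbb S(\min(i,\bullet))\to L\rho\mathrm{THH}(R(i);\psi).\tag{3.1}$$

The $\mathbb S^{G_i}$-linear extension of $R(i)\to R(i)\otimes\mathbb S^{G_i}$ is an equivalence. It carries the action which is trivial on $R(i)$ to the diagonal action. Hence, on the orbits over $G_i$, it identifies (3.1) with the map of Lemma 3.2. So (3.1) is an almost equivalence. Passing to the colimit over $i$ proves the claim, by Lemma 2.6(2).

The sectors of $\mathcal T$ are $\ell$-modules, so they are $T(2)$-acyclic. By Lemma 2.6(1) and (c), the equivalence on $\delta_0$ says that
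$$\begin{array}{ccc}\mathbb S_{T(2)}&\to&L\mathrm{TR}(\mathcal T)\\ \downarrow&&\downarrow\\ \mathbb S_{K(2)}&\to&(\operatorname{colim}_kL\rho\mathcal T(k))^{h\mathbb Z}\end{array}$$
is a pullback with vertical fiber $L\mathrm{TR}_c(\mathcal T)$. Applying $M_2^f$ to this fiber gives $F$, because $L_1^f=L_1$. The lower row consists of $\mathbb S_{K(2)}$-modules. These are $F$-acyclic, which gives the second claim. ∎

## 4. Local duality

We now show that $\Gamma_2\mathrm{TR}_c$ is dual to $\mathrm{TR}$. Put $\mathcal Z=\mathrm{THH}(\mathbb Z_p)$. Throughout the section, $(\mathcal R,n)$ denotes either $(\mathcal Z,0)$ or $(\mathcal T,1)$.

### 4.1. The Lichtenbaum–Quillen property

**Recollection 4.1** ([BM, AR]; see [BHLS, §7.1]). For $(A,n)=(\mathbb Z_p,0)$ or $(\ell,1)$,
$$V(n)_*\mathrm{THH}(A)=\mathbb F_p[\mu]\langle\lambda_1,\dots,\lambda_{n+1}\rangle,\qquad|\lambda_i|=2p^i-1,\quad|\mu|=2p^{n+1},$$
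with the $\lambda_i$ exterior. The Frobenius inverts $\mu$. The map $\ell\to\mathbb Z_p$ sends $\lambda_1$ to $\lambda_1$ and $\mu$ to $\mu^p$.

The module $V(n+1)_*\mathrm{THH}(A)$ is free on $1$ and a class $\epsilon$ of degree $2p^{n+1}-1$, which comes from $V(n+1)_*A$. For a nontrivial cyclic $p$-group $H$, write $\widehat H^*(H;\mathbb F_p)=\mathbb F_p[t^{\pm1}]\langle u\rangle$. Up to units, the Tate spectral sequence has $d_2\epsilon=t\mu$. For $A=\mathbb Z_p$ it has $d_{2p}t=t^{p+1}\lambda_1$ and $d_{2p}u=0$.

**Lemma 4.2.** *For every $j$, the ring $V(n)_*\mathcal R_j$ is as in Recollection 4.1, and $\varphi\colon V(n)_*\mathcal R_j\to V(n)_*\mathcal R_{j+1}^{tC_p}$ inverts $\mu$.*

*Proof.* Only $\mathcal T$ needs an argument. A finite spectrum can be moved into the coefficients of the Frobenius map [BHLS, §2.1]. So $V(1)\otimes\varphi$ is the map
$$\mathrm{THH}(\ell;B)\to\mathrm{THH}(\ell;B^{\otimes_\ell p})^{tC_p},\qquad B=V(1)\otimes\ell_{\psi^{p^j}}.$$
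The bimodule $B$ is $\mathbb F_p$, concentrated in degree zero. Neither it nor its multiplication depends on the twist. ∎

Let $r=|\lambda_1\cdots\lambda_{n+1}|$. By *row $s$* of a Tate spectral sequence we mean the part coming from $\pi_s$.

**Lemma 4.3.** *Let $1\ne H\subseteq G_j$.*

1. *Let $\mathcal N$ be an equivariant $\mathcal R_j$-module which is non-equivariantly free on one generator of degree $0$. The Tate spectral sequence for $V(n+1)_*\mathcal N^{tH}$ has $E_3=\mathbb F_p[t^{\pm1}]\langle u,\lambda_1,\dots,\lambda_{n+1}\rangle$. In particular, it vanishes above row $r$.*
2. *For $\mathcal N=\mathcal R_j$ and $H=C_p$, row $r$ of $E_\infty$ is nonzero in arbitrarily large total degrees.*

*Proof.* (1) The group $H$ acts trivially on $V(n)_*\mathcal N$, which has dimension at most one in each degree. It fixes $\epsilon$, because $\ell\to\mathcal T_j$ is $\mathbb Z$-equivariant. The generator of $\mathcal N$ is a $d_2$-cycle for degree reasons.

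For $\mathcal T_j$, the class $d_2\epsilon$ is a multiple of $t\mu$. The image of $\epsilon$ in $V(2)_*\mathcal Z$ is the same as in the untwisted case, where it supports the nonzero differential $t\mu^p$. So the multiple is nonzero. Multiplication by $t\mu$ is injective on the $E_2$-page for $V(n)$, and its cokernel is the stated $E_3$-page.

(2) Suppose first that $n=0$. After $d_{2p}$, only row $r$ has classes of total degree $-2\bmod2p$. The abutment is nonzero in these degrees.

Now let $n=1$. By Lemma 4.2 the abutment is $\mathbb F_p[\mu^{\pm1}]\langle\lambda_1,\lambda_2\rangle\{1,\epsilon\}$. It vanishes in degrees $-5\bmod2p$, and it is nonzero in arbitrarily large degrees $-3\bmod2p$.

The map $\mathcal T_j\to\mathcal Z$ is injective on $V(1)_{2p-1}$. Indeed, its composite to $\mathrm{THH}_{2p-1}(\mathbb Z_p;\mathbb F_p)$ does not depend on the twist. Hence $d_{2p}t=t^{p+1}\lambda_1$ and $d_{2p}u=0$. Also $d_{2p}\lambda_2=s\,t^p\lambda_1\lambda_2$ for some $s\in\mathbb F_p$. The four rows of $E_{2p+1}$ therefore lie in the following total degrees modulo $2p$:

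| row of | $1$ | $\lambda_1$ | $\lambda_2$ | $\lambda_1\lambda_2$ |
|---|---|---|---|---|
| degrees | $0,-1$ | $-1,-2$ | $2s-1,\ 2s-2$ | $2s-2,\ 2s-3$ |

Suppose $s=-1$. Then the top row has classes of degree $-5$. Later differentials into this row start in the first two rows, which vanish in degree $-4$. So these classes survive, a contradiction. Thus $s\neq-1$, and only the top row contributes to degree $-3$. ∎

**Corollary 4.4.** *The spectra $V(2)\otimes\rho\mathcal R(k)$ and $V(2)\otimes(\mathfrak m\otimes\rho\mathcal R)(k)$ are bounded above, uniformly in $k$.*

*Proof.* Tensor (2.1), for the shifted sectors $\mathcal R_{j+k}$, with $V(n+1)$. By Lemma 4.2, each $\varphi^{hH}$ is an isomorphism in all degrees above a uniform bound. The image of $\mathrm{can}$ has non-negative Tate filtration. By Lemma 4.3(1), it vanishes in degrees greater than $r$. This bounds $\rho\mathcal R(k)$, and (2.3) gives the other bound. ∎

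### 4.2. The dualizing module

**Theorem 4.5.** *There is an equivalence of $\mathrm{TR}(\mathcal R)$-modules*
$$I\Gamma_2\mathrm{TR}_c(\mathcal R)\simeq\Sigma^3\mathrm{TR}(\mathcal R).$$
*It identifies $\pi_{-3-m}\Gamma_2\mathrm{TR}_c(\mathcal R)$ with the Pontryagin dual of the profinite group $\pi_m\mathrm{TR}(\mathcal R)=\lim_J\pi_m\mathrm{TR}^J(\mathcal R)$.*

*Proof.* Put $D=\Gamma_2\mathbb S\otimes\mathfrak m\otimes\rho\mathcal R$. Let $P$ be the $\rho\mathcal R$-module in $G$-spectra which represents $X\mapsto\Sigma^{-3}I((D\otimes X)(0))$. Thus $P(k)=\Sigma^{-3}I(D(k))$.

The spectrum $\Gamma_2\mathbb S$ is a filtered colimit of finite extensions of desuspensions of $V(2)$. By Corollary 4.4, $D$ is a filtered colimit of $G$-spectra which are each bounded below and are uniformly bounded above. In particular, $P$ is bounded below.

Since $\mathfrak m$ is idempotent, Lemma 2.3(2) gives $P\simeq\rho\mathcal P$, where $\mathcal P=\Phi P$ is an $\mathcal R$-module. We must show that $\mathcal P$ is free.

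*Step 1: the sectors.* The functor $I$ exchanges restrictions with transfers. It also takes homotopy fixed points of bounded above spectra to homotopy orbits. Hence
$$\mathcal P_k\simeq\Sigma^{-3}I\Omega^kD,\qquad\Omega^kP\simeq\Sigma^{-3}I\Phi^kD.\tag{4.1}$$
These are equivalences of $\mathcal R_k$-modules. Indeed, $\Phi^k$ and $\Omega^k$ are given by tensoring with, and mapping out of, the same idempotent algebra $\widetilde{E}C_p$ for the group $p^kG$.

The functor $\Omega^k$ commutes with uniformly bounded above filtered colimits. So (2.2) gives
$$\Omega^kD\simeq\Gamma_2\operatorname{fib}(\varphi\colon\mathcal R_k\to\mathcal R_{k+1}^{tC_p}).$$
By Lemma 4.2,
$$V(n)_*\Omega^kD\cong\Sigma^{-1}\mathbb F_p\langle\lambda_1,\dots,\lambda_{n+1}\rangle\otimes\mathbb F_p[\mu^{\pm1}]/\mathbb F_p[\mu].$$
This is the dual of a free $V(n)_*\mathcal R_k$-module of rank one. Its top degree is $d-3$, where $d$ is the dimension of the top cell of $V(n)$. Explicitly, $d=1$ for $n=0$ and $d=2p$ for $n=1$.

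For the ring $A$ of Recollection 4.1 we have $V(n)\otimes A=\mathbb F_p$ and $\operatorname{Hom}_A(\mathbb F_p,A)\simeq\Sigma^{-d}\mathbb F_p$. It follows that $V(n)_*\mathcal P_k$ is free on a generator of degree $0$. As $\mathcal P_k$ is bounded below and $p$-complete, it is a free $\mathcal R_k$-module on a generator of degree $0$.

*Step 2: the Frobenius.* The spectrum $V(n)\otimes\Phi^kD=V(n)\otimes\mathcal R_k$ is connective. By (4.1) and (2.2), the Frobenius of $\mathcal P$ is an isomorphism on $V(n+1)$-homotopy in large degrees.

*Step 3: a generator.* Since $\mathcal P$ is connective, $\pi_0\mathrm{TR}(\mathcal P)\to\pi_0\mathcal P_0$ is surjective. Lifting a generator gives a module map $g\colon\mathcal R\to\mathcal P$ for which $g_0$ is an equivalence.

Suppose that $g_k$ is an equivalence. We have $g_{k+1}^{tC_p}\circ\varphi\simeq\varphi\circ g_k$. By Step 2 and Lemma 4.2, $g_{k+1}^{tC_p}$ is an isomorphism on $V(n+1)$-homotopy in large degrees.

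If $g_{k+1}$ is not an equivalence, it sends $1$ to a multiple of $p$, because $\pi_0\mathcal R_{k+1}=\mathbb Z_p$. It then induces zero on the $E_2$-pages of the Tate spectral sequences. So it sends the classes of Lemma 4.3(2) to classes detected above row $r$. These vanish by Lemma 4.3(1), a contradiction. By induction, $g$ is an equivalence.

*Step 4: the topology.* The map $\mathrm{TR}(\mathcal R)\to\mathrm{TR}^J(\mathcal R)$ is the cofiber of $P(J)_{hG_J}\to P(0)$, and the latter is dual to $D(0)\to D(J)^{hG_J}$. So $\pi_m\mathrm{TR}\to\pi_m\mathrm{TR}^J$ is continuous for the topologies coming from Pontryagin duality. The targets are finitely generated $\mathbb Z_p$-modules. Thus $\pi_m\mathrm{TR}\to\lim_J\pi_m\mathrm{TR}^J$ is a continuous bijection of compact groups, and hence a homeomorphism. ∎

## 5. The failure of the telescope conjecture

We now combine Proposition 3.4 and Theorem 4.5. Recall that $\mathcal J=\operatorname{fib}(\mathcal T\to\mathcal Z)$.

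### 5.1. The connective part

**Lemma 5.1.** *The spectrum $\mathrm{TR}_c(\mathcal J)$ is $T(1)$-acyclic. Its only nonzero homotopy group in degrees at most $2q-3$ is $\pi_q\cong\bigoplus_{j\ge0}\mathbb Z/p$.*

*Proof.* We have $\mathcal T_j=\ell\otimes_{\ell\otimes\ell}\ell$. After $K(1)$-localization, $\ell\otimes\ell$ is the ring of continuous functions from $1+p\mathbb Z_p$ to $L_{K(1)}\ell$. The two maps out of it are evaluations at distinct points. So $\mathcal T_j$ is $T(1)$-acyclic, and so is $\mathcal Z$.

By Proposition 2.8(1), $\mathcal T\to\mathcal Z$ is a $1$-almost equivalence. The first claim now follows from Lemma 2.6(1).

For the second, filter $\ell$ by the covers $\tau_{\ge wq}\ell$. In the induced equivariant filtration of $\mathcal T_j$, the first stage is $\mathcal J_j$ and the second stage is $2q$-connective. Their quotient is $\mathcal Z\otimes\Sigma^q\mathbb S(a)_{hp^j\mathbb Z}$, where $\mathbb S(a)$ is the sphere on which $\psi$ acts by $a$. Hence
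$$\tau_{<2q}\mathcal J_j\simeq\Sigma^q\,\mathbb Z_p/(a^{p^j}-1)=\Sigma^q\,\mathbb Z/p^{j+1},$$
with a generator of $G_j$ acting by $a^{\pm1}$.

For each subgroup of $G_j$, the invariants of this module equal the image of the norm. So the module is cohomologically trivial, and its homotopy orbits are $\mathbb Z/p$. The truncations therefore form a polygonic spectrum with zero Frobenius, and it receives a map from $\mathcal J$ with $2q$-connective fiber.

This polygonic spectrum is the direct sum of its sectors. By Lemma 2.3(3), its $\mathrm{TR}_c$ is $\bigoplus_j\Sigma^q\mathbb Z/p$. Finally, $\mathrm{TR}_c$ lowers connectivity by at most two. ∎

### 5.2. Duality

*Proof of Theorem A.* The spectra $\mathrm{TR}(\mathcal Z)$ and $\mathrm{TR}_c(\mathcal Z)$ are $K(\mathbb Z)$-modules, so they are $T(2)$-acyclic by Mitchell's theorem (see [LMMT]). Proposition 3.4 thus gives $F\simeq M_2^f\mathrm{TR}_c(\mathcal J)$. By Lemma 5.1, $\Gamma_1\mathrm{TR}_c(\mathcal J)\simeq\Gamma_0\mathrm{TR}_c(\mathcal J)$. We obtain a cofiber sequence
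$$\Gamma_0\mathrm{TR}_c(\mathcal J)\to F\to\Sigma\Gamma_2\mathrm{TR}_c(\mathcal J).\tag{5.1}$$

Under Theorem 4.5, the dual of $\mathcal T\to\mathcal Z$ is a map of $\mathrm{TR}(\mathcal T)$-modules
$$i_*\colon\mathrm{TR}(\mathcal Z)\to\mathrm{TR}(\mathcal T).$$
Dualizing (5.1) gives a cofiber sequence
$$\Sigma^2\operatorname{cof}(i_*)\to IF\to I\Gamma_0\mathrm{TR}_c(\mathcal J).\tag{5.2}$$

The third term is bounded above, so it is $T(2)$-acyclic. Therefore $\Sigma^2\mathrm{TR}(\mathcal T)\to IF$ is a $T(2)$-equivalence. The spectrum $IF$ is $T(2)$-local, because every $T(2)$-acyclic spectrum is $F$-acyclic. Hence $IF\simeq\Sigma^2L_{T(2)}\mathrm{TR}(\mathcal T)$.

In particular, $L_{T(2)}\mathrm{TR}(\mathcal T)$ is $F$-local. By Proposition 3.4 it is $L_F\mathbb S$. The formula for a general $X$ follows from $I(F\otimes X)=\operatorname{map}(X,IF)$. ∎

### 5.3. The homotopy groups

*Proof of Theorem B.* By Lemma 5.1, the first term of (5.1) is $q$-connective. The last term lies in degrees at most $-2$, since its dual is $\Sigma^2\operatorname{cof}(i_*)$. So these terms are $\tau_{\ge0}F$ and $\tau_{<0}F$. Lemma 5.1 then gives $\pi_mF$ for $-1\le m\le2q-4=4p-8$. In particular, $F\ne0$.

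For $m\ge0$, the group $\pi_{-2-m}F$ is the Pontryagin dual of $\pi_m\operatorname{cof}(i_*)$. The units $\mathbb S\to\mathcal T$ and $\mathbb S\to\mathcal Z$ have $(2p-3)$-connective fibers. So in degrees at most $2p-4$, both $\mathrm{TR}(\mathcal T)$ and $\mathrm{TR}(\mathcal Z)$ agree with
$$\mathrm{TR}(\mathbb S)\simeq\prod_{j\ge0}\Sigma^\infty_+BG_j.$$
In this range, $i_*$ is multiplication by
$$\xi=i_*(1)\in\pi_0\mathrm{TR}(\mathbb S)=W:=W(\mathbb Z_p).$$
By (5.2), the localization map induces an isomorphism of rings $W/(\xi)\cong\pi_0L_F\mathbb S$.

*The element $\xi$.* Consider perfect $\ell$-modules with a $\psi$-semilinear endomorphism. There is a trace map from their $K$-theory to $\mathrm{TR}(\mathcal T)$, and its ghost components are the traces of the iterates [LM, CLMPZ]. Restriction along $\ell\to\mathbb Z_p$ gives a map $K(\mathbb Z_p)\to\mathrm{TR}(\mathcal T)$.

The cofiber sequence $\Sigma^q\ell\to\ell\to\mathbb Z_p$ shows that the image of $1$ has ghost components $1-a^{\pm p^j}$. So it is a unit multiple of $[a]-1$. Since $K(\mathbb Z_p)$ is $T(2)$-acyclic, $[a]-1=\xi\eta$ for some $\eta\in W$.

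The element $\xi$ is not a unit, because $F\neq0$. The zeroth ghost component of $[a]-1$ has valuation one. Hence $\eta$ is a unit of the local ring $W$. As $a=(1+p)^{p-1}$, we conclude that
$$(\xi)=([a]-1)=([1+p]-1).$$
This proves the statement about $\pi_0L_F\mathbb S$. From now on we take $\xi=[a]-1$.

*Degree $-2$.* Let $e_j\in W$ be the transfer of $1$ from $p^jG$, so that $W=\prod_{j\ge0}\mathbb Z_pe_j$. The numbers $c_i=(a^{p^i}-a^{p^{i-1}})/p^i$, for $i\ge1$, are units. Comparing ghost components gives
$$\xi e_j=p^jf_j,\qquad f_j=\frac{a^{p^j}-1}{p^j}\,e_j+\sum_{i>j}c_ie_i.$$
The coefficient of $e_j$ in $f_j$ is divisible by $p$. So $e_0,f_0,f_1,\dots$ is a topological basis of $W$. Therefore
$$W/(\xi)\cong\mathbb Z_p\times\prod_{j\ge1}\mathbb Z/p^j,$$
and dualizing gives $\pi_{-2}F$. We also see that $\xi$ is a nonzerodivisor.

*The remaining degrees.* For $0<m\le2p-4$,
$$\pi_m\mathrm{TR}(\mathbb S)=\prod_jH_m(BG_j).$$
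This is $\prod_{j\ge1}\mathbb Z/p^j$ for odd $m$, and zero for even $m$.

If $i\le j$, then $e_i$ acts on the $j$-th factor by the transfer for a subgroup of index $p^i$ followed by the projection. That is multiplication by $p^i$. If $i>j$, then $e_i$ acts by zero, because restricting the $j$-th factor to $p^jG$ factors through $\pi_m\mathbb S=0$.

So $W$ acts on the $j$-th factor through its $j$-th ghost component. For $\xi$ this component is $a^{p^j}-1\equiv0\pmod{p^j}$, and so $\xi$ acts by zero. It follows that
$$\pi_m\operatorname{cof}(i_*)\cong\prod_{j\ge1}\mathbb Z/p^j\qquad(1\le m\le2p-4).$$
Dualizing gives $\pi_{-2-m}F\cong\bigoplus_{j\ge1}\mathbb Z/p^j$. ∎

**Remark 5.2.** The unit of $L_{T(2)}\mathrm{TR}(\mathcal T)$ factors through $L_{T(2)}K(R(0))\simeq L_{T(2)}K(\ell^{h\mathbb Z})$. By Proposition 3.4, $F$ is a retract of $F\otimes K(\ell^{h\mathbb Z})$. So every group in Theorem B occurs in the height two counterexample of [BHLS].
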